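# Branching laws for the Arthur packets of complex orthogonal groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all the members of the Arthur packets of $\mathrm{SO}_{N+1}(\mathbb C)\times\mathrm{SO}_N(\mathbb C)$ that carry a non-zero $\mathrm{SO}_N(\mathbb C)$-invariant linear form. The answer is a list of inequalities on the Langlands parameter. For these groups it proves the conjecture of Gan, Gross and Prasad on Arthur packets. It also shows that their conjecture on $L$-packets of Arthur type fails, and gives all the exceptions. The proof rests on a criterion valid for every irreducible representation, and on the description of the packets by Mœglin and Renard.

## 1. Introduction

Let $G=\mathrm{SO}_{N+1}(\mathbb C)\times\mathrm{SO}_N(\mathbb C)$, with $N\ge2$, and let $H$ be $\mathrm{SO}_N(\mathbb C)$ embedded diagonally. An irreducible Casselman–Wallach representation of $G$ is *distinguished* if it has a non-zero continuous $H$-invariant linear form. Such a form is unique up to a scalar [SZ]. We want to find the distinguished members of the Arthur packets of $G$, since these govern the periods of automorphic forms at a complex place.

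Gan, Gross and Prasad [GGP] introduced the notion of a *relevant* pair of Arthur parameters, and made two conjectures over every local field. The first says that the $L$-packet inside an Arthur packet has a distinguished member exactly when the pair is relevant. The second says that a distinguished member of an Arthur packet lies in the packet of some relevant pair. They leave open, even conjecturally, which members of a whole packet are distinguished and how many there are.

We settle these three questions for $G$. Mœglin and Renard [MR], building on Barbasch and Vogan, give the Langlands parameters of all the members of the packets. Relevance amounts to a system of inequalities between the multiplicities of characters in a Langlands parameter. We show that a member is distinguished exactly when its own parameter satisfies these inequalities, except that certain ones may fail by one unit (Theorem 3.3). The second conjecture follows. The first is false for $\mathrm{SO}_6\times\mathrm{SO}_5$, and its exceptions form one explicit family. Bessel models of higher corank and Fourier–Jacobi models are not treated here.

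The generic case was known [Fr, Ch]. For archimedean general linear groups, the non-tempered conjecture is a theorem of Chen–Chen [CC] and Boisseau [Bo], following the $p$-adic work of Gurevich and Chan [Cha]. For other work on classical groups see [CCW].

Our method follows the principle of [BZSV] that a period is governed by a symplectic representation of the dual group. The sheaf we attach to that representation is Lysenko's theta sheaf [Ly], used for Coulomb branches in [BDFRT]. For the link with Koszul duality see [BFT]. The comparison in codimension one is modelled on [So] and [GR], and the rank one calculation is an algebraic form of the one in [Sa]. The moment map description of relevance is in [GGP, §4].

Section 2 states a criterion for an arbitrary irreducible representation, for a class of pairs $(G,H)$. Section 3 recalls the packets and states the main theorem. Sections 4 and 5 compute the multiplicity functor on projective bimodules and match it with the theta sheaf, and Section 6 deduces the criterion. Sections 7 and 8 prove the two directions of the main theorem. Section 9 draws the consequences.

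## 2. Notation and a criterion for complex groups

### 2.1. The pairs considered

Let $G$ be a connected complex reductive group, with $T\subset B$, $W$ and $\rho$ as usual, and with dual group $\hat G\supset\hat T$. We regard elements of $X_*(T)=X^*(\hat T)$ as linear forms on $\mathfrak t^*$. As in [MR, §2], the irreducible representations are the $\bar X(\lambda,\mu)$, where $\lambda-\mu\in X^*(T)$. The Langlands parameter of $\bar X(\lambda,\mu)$ is $z\mapsto z^\lambda\bar z^\mu$.

Let $H\subset G$ be connected reductive, with $H\cap B=1$ and $\mathfrak g=\mathfrak h\oplus\mathfrak b$. Let $\mathbf M$ be a symplectic representation of $\hat G$ whose weights $\Theta=\Theta^+\sqcup-\Theta^+$ have multiplicity one.

**Definition 2.1.** We say that $\mathbf M$ is *dual* to $(G,H)$ if the following hold.

- **(D1)** For each simple root $\alpha$, the set $\Theta^+\setminus s_\alpha\Theta^+$ has two elements $\theta_\alpha,\theta'_\alpha$. Their sum is $\alpha^\vee$, and $\theta_\alpha(\alpha)=1$, $\theta_\alpha(\rho)=\frac12$. In the minimal parabolic $P_\alpha$, the group $H\cap P_\alpha$ is conjugate to $\theta_\alpha(\mathbb C^\times)$.
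- **(D2)** Every weight is $W$-conjugate to some $\theta_\alpha$ or $\theta'_\alpha$.
- **(D3)** No weight lies in the span of two coroots.

### 2.2. The quadratic forms of a parameter

Fix $\pi=\bar X(\lambda,\mu)$. Let $\hat G'\supset\hat T$ be the connected subgroup whose roots are the $\beta^\vee$ with $\beta^\vee(\lambda)\in\mathbb Z$. Let $\mathbf M'$ be the sum of the weight spaces with $\theta(\lambda)\in\frac12+\mathbb Z$. For $\xi\in\lambda+X^*(T)$, the weights positive on $\xi$ span a Lagrangian $\mathbf M_\xi\subset\mathbf M'$. Put
$$E=\mathbf M_\lambda\cap\mathbf M_\mu,\qquad \mathfrak s=\bigoplus_{\beta^\vee(\lambda)<0,\ \beta^\vee(\mu)<0}\hat{\mathfrak g}'_{\beta^\vee}.$$

For $y\in\mathfrak s$, the Lagrangian $\exp(y)\mathbf M_\lambda$ is the graph of a symmetric map from $\mathbf M_\lambda$ to the opposite Lagrangian $\mathbf M_\lambda^*$. Let $q_y$ be the restriction to $E$ of this symmetric form. Then
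$$q_y(v,v')=\langle yv,v'\rangle+O(y^2),\qquad \ker q_y\cong\exp(y)\mathbf M_\lambda\cap\mathbf M_\mu .\tag{2.1}$$

**Definition 2.2.** An *obstruction* for $\pi$ consists of a smooth variety $Y$, a morphism $y:Y\to\mathfrak s\setminus\{0\}$, and a subbundle $I\subset E\times Y$ isotropic for $q_y$, such that the top Chern class of $E/I$ is non-zero in $H^*(Y,\mathbb C)$.

**Theorem 2.3.** *Suppose that $\mathbf M$ is dual to $(G,H)$, and let $\pi$ be irreducible.*

*(a) $\dim\mathrm{Hom}_H(\pi,\mathbb C)\le1$.*

*(b) $\pi$ is distinguished if and only if it has no obstruction.*

*(c) If some $v\in E$ satisfies $q_y(v,\cdot)\ne0$ for all small $y\neq0$, then $\pi$ is distinguished.*

We call a vector $v$ as in (c) *rigid*. The proof is in Section 6.

## 3. Orthogonal groups and their Arthur packets

### 3.1. The dual representation

Take $(G,H)$ as in the introduction. Then $\hat G=\mathrm{SO}(V)\times\mathrm{Sp}(V')$, with $\dim V$ even.

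**Lemma 3.1.** *$\mathbf M=V\otimes V'$ is dual to $(G,H)$.*

*Proof.* It is well known that $H$ has a free open orbit on $G/B$. Let $\Theta^+$ consist of the weights positive on $\rho$. Those with value $\frac12$ on $\rho$ are the linear forms in the classical interlacing inequalities, and they are linearly independent. Conditions (D2), (D3) and the numerical part of (D1) hold by inspection.

Since $G/H\cong\mathrm{SO}_{N+1}$ has finite Picard group, the valuations of its colours are linearly independent. They cut out the highest weights of $\mathbb C[G/H]$, so they are multiples of the interlacing forms. No coroot is such a multiple. By Luna's description of colours [Lu], each simple root $\alpha$ therefore moves two colours, whose valuations have sum $\alpha^\vee$. These valuations must be $\theta_\alpha$ and $\theta'_\alpha$, which is the last assertion of (D1). ∎

### 3.2. The packets

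Write $|z|=z\bar z$ and $\omega(z)=z^{1/2}\bar z^{-1/2}$. Let $R_a$ be the irreducible representation of $\mathrm{SL}_2$ of dimension $a$, with $R_0=0$. Given a Langlands parameter of $G$ and a unitary character $\chi$ of $\mathbb C^\times$, let $n_k(\chi)$ and $n'_k(\chi)$ be the multiplicities of $\chi|\cdot|^{k/2}$ in $V$ and in $V'$. Consider the inequalities
$$n_{k+1}(\chi)\le n'_k(\chi),\qquad n'_{k+1}(\chi)\le n_k(\chi)\qquad(k\ge0).\tag{3.1}$$

An Arthur parameter $\psi=(\psi_V,\psi_{V'})$ is *relevant* if the summands $\chi R_a$ of one component can be matched with summands $\chi R_{a\pm1}$ of the other, leaving unmatched only summands $\chi R_1$. Solving for the matching from the largest summand downwards, one sees that $\psi$ is relevant exactly when its Langlands parameter $\phi_\psi$ satisfies (3.1).

Two chains of inequalities in (3.1) play a special role. They say that the following sequences, indexed from $0$, are non-increasing:
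$$(x_k)=(n_0(1),n'_1(1),n_2(1),n'_3(1),\dots),\qquad (t_k)=(n'_0(\omega),n_1(\omega),n'_2(\omega),\dots).$$

Let $(D_k)$ be the sequence $(x_k)$ of $\phi_\psi$. Call $k\ge1$ *admissible* for $\psi$ if $D_k$ is even and positive, and if $D_{k-2}>D_k$ when $k\ge2$. Let $\partial_k$ be the virtual Langlands parameter attached to
$$\omega R_k+\omega^{-1}R_k-R_{k+1}-R_{k-1},$$
placed on $V$ for even $k$ and on $V'$ for odd $k$.

**Proposition 3.2** ([MR, Théorèmes 6.12 and 10.1, and §7]). *The members $\pi(\psi,J)$ of the packet $\Pi(\psi)$ are indexed by the sets $J$ of admissible integers. The Langlands parameter of $\pi(\psi,J)$ is $\phi_\psi+\sum_{k\in J}\partial_k$. This representation is irreducibly induced from a member of a unipotent packet and from the characters $\chi\circ\det_a$ attached to the pairs of summands $\chi^{\pm1}R_a$ with $\chi\ne1$.*

Here adding $\partial_k$ is the replacement of $F^j\otimes F^j$ by $F^j\otimes\tilde F^j$ in [MR, §7]. The outer automorphism of $\mathrm{SO}(V)$ does not affect Theorem 2.3, so we ignore it.

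For $\pi(\psi,J)$, the multiplicities are even functions of $k$. With brackets denoting indicator functions, we have
$$x_k-x_{k+2}=D_k-D_{k+2}-[k\in J]-[k+2\in J].$$
Hence $n_{k+2}(\chi)\le n_k(\chi)$ and $n'_{k+2}(\chi)\le n'_k(\chi)$ for $k\ge0$, with one kind of exception. For $k\in J$ it may happen that
$$x_{k+2}=x_k+1,\quad\text{and then }x_k\text{ is odd and }t_{k-1}>t_{k+1}.\tag{3.2}$$

### 3.3. The branching law

Call $k$ an *ascent* if $x_{k+1}>x_k$.

**Theorem 3.3.** *Let $\pi$ belong to an Arthur packet of $\mathrm{SO}_{N+1}(\mathbb C)\times\mathrm{SO}_N(\mathbb C)$. Then $\pi$ is distinguished if and only if its Langlands parameter satisfies the following two conditions.*

*(i) All the inequalities (3.1) hold, except possibly those of the form $x_{k+1}\le x_k$.*

*(ii) Every ascent $k$ satisfies $k\ge1$, $x_{k+1}=x_k+1$ and $t_{k-1}>t_k$. In addition, $x_{k-1}=x_k$ if $k\ge2$, and $x_0=x_2$ if $k=1$.*

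The proof is in Sections 7 and 8.

## 4. Reduction to Verma modules

In Sections 4 to 6 we are in the setting of Theorem 2.3.

### 4.1. The multiplicity functor

Let $U=U(\mathfrak g)$, with centre $Z$. Choose a maximal compact subgroup of $G$ containing one of $H$, and view Harish-Chandra modules as $U$-bimodules. The algebraic invariant forms on a bimodule $P$ are the linear forms on
$$m(P)=P/(\mathfrak hP+P\mathfrak h)\cong(P/\mathfrak hP)^H .$$

For a left module $M$, put $\Psi(M)=M/\mathfrak hM$. An element $b\in m(P)$ gives a natural map $\Psi(M)\to\Psi(P\otimes_UM)$, namely $v\mapsto b\otimes v$.

Let $\Delta(\xi)$ be the Verma module of highest weight $\xi-\rho$. It is free over $U(\mathfrak h)$ on its highest vector $v_\xi$, so $\Psi(\Delta(\xi))=\mathbb C$. We get a map
$$j:m(P)\to\Psi(P\otimes_U\Delta(\xi)),\qquad b\mapsto b\otimes v_\xi .$$
Below, $F$ denotes a finite-dimensional algebraic representation of $G$.

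**Lemma 4.1.** *The right $Z$-module $m(F\otimes U)$ is free of rank $\dim F$. If $\theta(\xi)\notin\mathbb Q$ for all $\theta\in\Theta$, then $j$ is bijective on its fibre at $\xi$.*

*Proof.* The nilpotent elements of $\mathfrak h^\perp$ are the images of the conormal vectors to the finitely many $H$-orbits on $G/B$. They therefore have codimension $\dim T$ in $\mathfrak h^\perp$. So $U/U\mathfrak h$ is $H$-equivariantly free over $Z$, and $m(F\otimes U)=(F\otimes U/U\mathfrak h)^H$ is free.

We claim that the stabilizer of a point in a non-open orbit contains a one-parameter subgroup whose image in the abstract Cartan is a non-zero multiple of a weight in $\Theta$. Choose a simple root $\alpha$ that raises the orbit. The point is fixed by the connected stabilizer of the corresponding line $\mathbb P^1$. If the raised orbit is open, the claim follows from (D1). Otherwise it follows by induction, because the images at two fixed points of the line are equal or differ by $s_\alpha$.

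For $\xi$ as in the statement, the non-open orbits thus support no equivariant twisted $D$-module. By Beilinson–Bernstein localization, every right $(\mathfrak g,H)$-module with this central character is a multiple of the simple module $Q=(U/\mathfrak hU)\otimes_Z\mathbb C_\xi$. Apply this to $X=(P/\mathfrak hP)\otimes_Z\mathbb C_\xi$, where $P=F\otimes U$. We get $X=X^H\otimes Q$. Tensoring with $\Delta(\xi)$ shows that $j$ is bijective, and this gives the rank. ∎

**Corollary 4.2.** *For irreducible $\pi$, the space $\mathrm{Hom}_H(\pi,\mathbb C)$ is dual to $m(\pi)$.*

*Proof.* The bimodule $\pi$ is a quotient of some $F\otimes I$, where $I=U\otimes_Z\mathbb C_\xi$ is a spherical principal series [Du]. By the lemma, $F\otimes I$ has exactly $\dim F$ independent algebraic invariant forms.

Twist $I$ by $|f|^s$, where $f$ is a $B$-eigenfunction on $G/H$ vanishing off the open orbit. For $\mathrm{Re}\,s\gg0$, integration over the open orbit gives $\dim F$ independent continuous invariant forms. They continue meromorphically in $s$, and the limit of their span at $s=0$ has the same dimension. So every algebraic invariant form on $F\otimes I$ is continuous. The Casselman–Wallach functor is exact, so the same holds for $\pi$. ∎

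### 4.2. Inclusions of Verma modules

For $\nu\in X^*(T)$ put
$$g^\pm_\nu(\xi)=\prod_{\theta\in\pm\Theta^+}\ \prod_{0\le i<\theta(\nu)}\big(\theta(\xi)+\tfrac12+i\big),\qquad \Gamma_\Theta(\xi)=\prod_{\theta\in\Theta^+}\Gamma\big(\tfrac12+\theta(\xi)\big).$$
Then $\Gamma_\Theta(\xi+\nu)/\Gamma_\Theta(\xi)=\pm g^+_\nu(\xi)/g^-_\nu(\xi)$.

Let $h_\alpha\in\mathfrak h\cap\mathfrak p_\alpha$ be conjugate to $\theta_\alpha$. Normalize the negative root vector $f_\alpha$ by $h_\alpha\in f_\alpha+\mathfrak b$. Let $\eta$ be the character of $U(\mathfrak n^-)$ with $\eta(f_\alpha)=1$ for all simple $\alpha$.

Every inclusion $\Delta(\xi')\subset\Delta(\xi)$ is given by a product $u$ of Shapovalov elements, and their leading terms show that $\eta(u)\ne0$. Normalize by $\eta(u)=1$, and let $\gamma(\xi,\xi')$ be the scalar by which the inclusion acts on $\Psi$. These scalars are multiplicative under composition. On a hyperplane $\beta^\vee(\xi)=n$, with $\beta>0$ and $n$ a positive integer, $\gamma(\xi,s_\beta\xi)$ is a polynomial.

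**Lemma 4.3.** *On this hyperplane, $\gamma(\xi,s_\beta\xi)^2=\pm\Gamma_\Theta(\xi)/\Gamma_\Theta(s_\beta\xi)$.*

*Proof.* First let $\beta=\alpha$ be simple. Then $f_\alpha^nv_\xi=p(h_\alpha)v_\xi$, where $p$ is the characteristic polynomial of $h_\alpha$ on the $n$-dimensional quotient of $\mathbb C[f_\alpha]v_\xi$. Hence
$$\gamma(\xi,s_\alpha\xi)=p(0)=(-1)^n\prod_{i=0}^{n-1}\big(\theta_\alpha(\xi)-\tfrac12-i\big).\tag{4.1}$$
Replacing $\theta_\alpha$ by $\theta'_\alpha$ changes only the sign, so (D1) gives the formula.

If $\beta$ is not simple, choose a simple $\alpha$ with $\alpha^\vee(\beta)>0$. Let $\xi$ be general subject to $\alpha^\vee(\xi)=-k$, for a positive integer $k$. Compare the two chains
$$\Delta(s_\beta\xi)\subset\Delta(\xi)\subset\Delta(s_\alpha\xi),\qquad \Delta(s_\beta\xi)\subset\Delta(s_\alpha s_\beta\xi)\subset\Delta(s_\alpha\xi).$$
By induction on the height of $\beta$, the formula holds for three of the four inclusions. Their scalars are non-zero by (D3), so it holds for the fourth. Such $\xi$ are Zariski dense in the hyperplane. ∎

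### 4.3. The image of $j$

Away from the hyperplanes $\beta^\vee\in\mathbb Z$, there is a canonical decomposition $F\otimes\Delta(\xi)=\bigoplus_\nu F_\nu\otimes\Delta(\xi+\nu)$. So $j(b)$ has components $c_\nu(b)$, which are rational functions of $\xi$ with values in $F_\nu$.

**Lemma 4.4.** *At the generic point of any hypersurface other than these hyperplanes, the image of $j$ generates $\bigoplus_\nu g_\nu^+F_\nu$.*

*Proof.* By Lemma 4.1, only the hyperplanes $\mathfrak H=\{\theta=c\}$ with $\theta\in\Theta^+$ need attention. At a very general point of $\mathfrak H$, all maps between the spaces $F_\nu$, for fixed $\nu$ and varying $F$, come from bimodule maps [BG]. So the image is a direct sum, and its order of vanishing on $F_\nu$ is an integer $a(\nu,c)\ge0$ independent of $F$.

Let $a^0(\nu,c)$ be the order of $g_\nu^+$. It equals $1$ if $c\in\frac12+\mathbb Z$ and $c<0<c+\theta(\nu)$, and $0$ otherwise. We show that $a=a^0$.

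Take $\alpha^\vee(\xi)$ a large integer, with $\xi$ otherwise general, and apply the naturality of $b$ to $\Delta(s_\alpha\xi)\subset\Delta(\xi)$. This gives
$$\gamma(\xi,s_\alpha\xi)\,c_\nu(b)(\xi)=\gamma\big(\xi+\nu,s_\alpha(\xi+\nu)\big)\,A_\alpha\,c_{s_\alpha\nu}(b)(s_\alpha\xi).$$
Here the dynamical Weyl operator $A_\alpha$ is an invertible rational function of $\alpha^\vee(\xi)$ alone [EV]. By (4.1) and (D1), the quotient of the second $\gamma$ by the first is $\pm g^+_\nu(\xi)/g^+_{s_\alpha\nu}(s_\alpha\xi)$. By density, we obtain an identity of rational functions. So $a-a^0$ is invariant under the action of $W$ on pairs $(\nu,\mathfrak H)$.

By (D2), some $w\in W$ sends $\theta$ into $-\Theta^+$. Then $a^0$ vanishes at one of $(\nu,\mathfrak H)$ and $(w\nu,w\mathfrak H)$. Hence $a\ge a^0$.

Let $C$ be the set of extremal weights of the irreducible $F$ with $F^H\ne0$. A non-zero $H$-fixed vector has non-zero image in $F/\mathfrak nF$, because $\mathfrak g=\mathfrak h+\mathfrak b$. So $a=0$ at the lowest weight of such an $F$, and therefore $a=a^0$ on $C$. The set $C$ is symmetric. Moreover $C+C=X^*(T)$, because $G/H$ is affine and has a free open $B$-orbit.

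Write $\nu=\nu_1+\nu_2$ with $\nu_i\in C$. Composing natural maps gives
$$a(\nu,c)\le a^0(\nu_1,c)+a^0(\nu_2,c+\theta(\nu_1)).$$
If the $\theta(\nu_i)$ have opposite signs, order them so that the first step moves $c$ away from $0$. The right side is then $a^0(\nu,c)$, as it also is when the signs agree. ∎

## 5. Identification of the multiplicity functor

### 5.1. Soergel's functor and its twists

We may assume that $\mu$ is dominant for the integral roots. Let $W'$ be the Weyl group of $\hat G'$, and put $\Xi=W'\lambda$. Let $\hat P_\xi\subset\hat G'$ be the parabolic whose roots are non-negative on $\xi$. Then $\Xi$ is the set of $\hat T$-fixed points of $\mathcal Y=\hat G'/\hat P_\lambda$. An *edge* with label $\beta^\vee$ is a pair $e=(\xi,\xi')$ in $\Xi$ with $\xi'=s_\beta\xi<\xi$. Edges correspond to the $\hat T$-stable curves of $\mathcal Y$.

Let $A$ be the completed local ring of $\mathfrak t^*$ at $0$, with tautological point $\zeta$. Let $\Delta_A(\xi)$ be the Verma module with parameter $\xi+\zeta$. Let $\mathcal P$ be the category of finite sums of projective covers of the $\bar X(\xi,\mu)$, $\xi\in\Xi$, among Harish-Chandra $(U,U\otimes_ZA)$-bimodules. We use the following known facts [BG, So, Fi, BM].

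1. The functor $P\mapsto M_P=P\otimes\Delta_A(\mu)$ is fully faithful. Its values are projective in the deformed category $\mathcal O$, with Verma flags indexed by $\Xi$.
2. There is an equivalence $P\mapsto\mathcal E_P$ from $\mathcal P$ to the sums of intersection complexes of $\hat P_\mu$-orbits on $\mathcal Y$, with morphisms $\mathrm{Hom}^*_{\hat T}\otimes A$. The cover of $\bar X(\xi,\mu)$ corresponds to the orbit of $\xi$.
3. Soergel's functor $\mathbb V(P)=\mathrm{Hom}(P_{\rm ad},M_P)$, where $P_{\rm ad}$ is the antidominant projective, equals $H^*_{\hat T}(\mathcal E_P)\otimes A$. Over $\mathrm{Frac}\,A$, this respects the decompositions indexed by $\Xi$.
4. At a height one prime of $A$ that is not a label, $M_P$ is a sum of Verma modules. At a label $\beta^\vee$, it is a sum of Verma modules and of fibre products
$$\{(a,b)\in\Delta_A(\xi)\oplus\Delta_A(\xi'):a\equiv\iota(b)\bmod\beta^\vee\},\tag{5.1}$$
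where $\iota$ is the normalized inclusion along an edge.

An *edge function* $u$ assigns to each edge $e$ a non-zero element $u_e$ of the residue field of its label. Define a lattice $\mathbb V^u(P)$ in $\mathbb V(P)\otimes\mathrm{Frac}\,A$ as the intersection of the following localizations. At a height one prime that is not a label, take that of $\mathbb V(P)$. At a label, multiply that of $\mathbb V(P)$ by local units $(z_\xi)$ satisfying $z_\xi/z_{\xi'}\equiv u_e$ on the edges with that label.

Call $u$ *flat* if it has the following property for every prime $\mathfrak q$ generated by two independent labels. On the edges with label in $\mathfrak q$, the $u_e$ are units at $\mathfrak q$, and their oriented product around any cycle is $1$ modulo $\mathfrak q$.

Write $\mathrm e(\cdot)$ for the product of the weights of a representation of $\hat T$, and put $E_\xi=\mathbf M_\xi\cap\mathbf M_\mu$. We consider edge functions satisfying
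$$u_e^2=c_e\,\frac{k_\xi\,\mathrm e(E_\xi)}{k_{\xi'}\,\mathrm e(E_{\xi'})}\qquad\text{for some }c_e\in\mathbb C^\times,\ k_\xi\in A^\times.\tag{5.2}$$

**Lemma 5.1.** *All flat edge functions satisfying (5.2) give isomorphic functors $\mathbb V^u$.*

*Proof.* Units of $A$ have square roots. After rescaling the components by units, the quotient of two such functions is therefore constant on each edge. By flatness, this quotient has product $1$ around the cycles in any orbit of a reflection subgroup of rank two.

The group $W'$ is presented by its reflections and the relations that hold in these subgroups. The stabilizer of $\lambda$ is generated by reflections. So the quotient has product $1$ around every cycle, and a constant rescaling removes it. ∎

**Proposition 5.2.** *On $\mathcal P$ we have $m\cong\mathbb V^u$, with $u$ flat and satisfying (5.2).*

*Proof.* Let $\mathrm{Wh}$ be the functor of $\eta$-coinvariants. Choose an element of $\mathrm{Wh}(P_{\rm ad})$ lifting the generator for the antidominant Verma module. It gives a map $\mathrm{Hom}(P_{\rm ad},-)\to\mathrm{Wh}$, as in [Ba]. This map is bijective on Verma modules, since $\eta$ is non-zero on their inclusions. It is therefore bijective on modules with a Verma flag.

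Over $\mathrm{Frac}\,A$, identify $\Psi$ with $\mathrm{Wh}$ by means of highest vectors. On (5.1), the gluing condition becomes $a\equiv b$ for $\mathrm{Wh}$ and $a\equiv\gamma b$ for $\Psi$. So $\Psi(M_P)=\mathbb V^\gamma(P)$, where $\gamma_e=\gamma(\xi+\zeta,\xi'+\zeta)$.

The function $\gamma$ is flat. Its values are units at $\mathfrak q$ by Lemma 4.3 and (D3). Modulo $\mathfrak q$, the Verma modules of a connected component all embed in the dominant one, and $\gamma$ is multiplicative.

Put $g^\pm_\xi=g^\pm_{\xi-\mu}(\mu+\zeta)$. The lattice $m(P)$ is free. By Lemma 4.1 and (D3), it equals $\Psi(M_P)$ at the primes generated by coroots. By Lemma 4.4, it equals $g^+\Psi(M_P)$ at the other height one primes. Dividing by $g^+$ gives $m\cong\mathbb V^u$, with $u_e=\gamma_e\,g^+_{\xi'}/g^+_\xi$. This function is flat, and
$$u_e^2=\pm\,g^+_{\xi'}g^-_{\xi'}\big/g^+_\xi g^-_\xi .$$
Now $g^+_\xi g^-_\xi$ is a unit times $\mathrm e(\mathbf M_\xi/E_\xi)$. Also $\mathrm e(\mathbf M_\xi)\equiv\mathrm e(\mathbf M_{\xi'})$ modulo the label. This gives (5.2). ∎

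### 5.2. The theta sheaf

Let $E$ have dimension $d\ge1$. Let $p$ be the projection from the universal quadric in $\mathrm{Sym}^2E^*\times\mathbb P(E)$ to $\mathrm{Sym}^2E^*$, and let $h$ be the hyperplane class. The classes $1,h,\dots,h^{d-2}$ split off constant summands of $p_*\mathbb C$. Let $\mathcal G_E$ be the complement. For $E=0$, put $\mathcal G_E=\mathbb C$.

At a form of corank $k$, the stalk of $\mathcal G_E$ vanishes if the rank is odd. If the rank is even, it is one-dimensional and pure, in degree $d+k-2$. The complex $\mathcal G_E$ is self-dual up to shift. These degrees therefore show that it is, up to shift, the intersection complex of the largest stratum of even rank, with coefficients in the square root of the discriminant. Its stalk at $0$ is spanned by $h^{d-1}$.

Suppose that a torus preserves a form $q$ of even rank $2r$. In equivariant cohomology, $h^{d-1}$ restricts to $\epsilon$ times a generator of the stalk at $q$, where
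$$\epsilon^2\in\mathbb C^\times\cdot\mathrm e(E/\ker q).\tag{5.3}$$
Indeed, for $r>0$ the group $\mathrm O_{2r}\times\mathrm{GL}(\ker q)$ acts on the stalk by the determinant of its first factor. So $\epsilon$ is a constant times the Euler class of $\mathrm{SO}_{2r}$. The constant is non-zero, because a maximal torus has $d$ isolated fixed points on the quadric, so that $1,\dots,h^{d-1}$ are independent.

Now stratify the Lagrangian Grassmannian of $\mathbf M'$ by $k=\dim(\Lambda\cap\mathbf M_\mu)$. On each stratum, $\det\Lambda\cong\det(\Lambda\cap\mathbf M_\mu)^2$ up to a constant line. This defines a double cover of the bundle of volume forms on $\Lambda$. The theta sheaves [Ly] are the intersection complexes of the resulting sign local systems, for $k=0$ and $k=1$. In the chart of Lagrangians that are graphs over $\mathbf M_\xi$, the theta sheaf with $k\equiv\dim E_\xi$ is a shifted pullback of $\mathcal G_{E_\xi}$.

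The variety $\mathcal Y$ maps to this Grassmannian by $g\hat P_\lambda\mapsto g\mathbf M_\lambda$. Along an edge, the involution $\theta\mapsto-s_\beta\theta$ preserves the set of weights of $\mathbf M_\xi$ that are not weights of $\mathbf M_{\xi'}$. It has no fixed point, by (D3). So the parity of $\dim E_\xi$ is constant, and the determinant bundle has even degree on each $\hat T$-stable curve. That bundle therefore has a square root on $\mathcal Y$.

Using this square root, pull back the theta sheaf of the right parity. We obtain a complex $\mathcal K$ of mixed Hodge modules on $\mathcal Y$, equivariant under a finite cover of $\hat P_\mu$. After a shift and a twist, each stalk is one-dimensional, lies in even degree, and has weight equal to its degree. Let $\kappa_\xi$ be the section $h^{d-1}$ of $\mathcal K$ on the open cell centred at $\xi$, with $\kappa_\xi=1$ if $E_\xi=0$.

**Proposition 5.3.** *On $\mathcal P$ we have $m(P)\cong\mathrm{Hom}^*_{\hat T}(\mathcal K,\mathcal E_P)\otimes A$.*

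*Proof.* The right side is free, by parity and the filtration by Schubert cells. Evaluating on the $\kappa_\xi$ embeds it in $\mathbb V(P)\otimes\mathrm{Frac}\,A$. By the localization theorem, it equals $\mathbb V(P)$ at the height one primes that are not labels.

At a label, we may restrict to the curves with that label and the remaining fixed points. At a general point of the curve of an edge $e$, the sections $\kappa_\xi$ and $\kappa_{\xi'}$ are $\epsilon_\xi$ and $\epsilon_{\xi'}$ times one generator, as in (5.3). If $a_\xi\epsilon_\xi\equiv a_{\xi'}\epsilon_{\xi'}$, then $a_\xi\kappa_\xi$ and $a_{\xi'}\kappa_{\xi'}$ glue to a section on the curve. When the $a$'s are local units, this section generates every localized stalk. So our lattice is $\mathbb V^u$, with $u_e=\epsilon_\xi/\epsilon_{\xi'}$. Formula (5.3) gives (5.2).

For flatness, let $S$ be the subtorus defined by $\mathfrak q$. By (D3) and (5.3), each $\kappa_\xi$ generates the localized $S$-equivariant stalks at all $S$-fixed points of its cell. These stalks thus form a local system on $\mathcal Y^S$, and the $u_e$ modulo $\mathfrak q$ are its transition functions. The components of $\mathcal Y^S$ are flag varieties, hence simply connected. So $u$ is flat. Now apply Lemma 5.1 and Proposition 5.2. ∎

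## 6. Proof of Theorem 2.3

For a complex $\mathcal A$ of weights $\le0$, put $\mathcal A^+=\bigoplus_i\mathrm{gr}^W_i\,{}^pH^i(\mathcal A)[-i]$. There are no non-zero morphisms from a complex of weights $<0$ to a complex of weight $0$ [Sai]. So the projections lift to a morphism $\mathcal A\to\mathcal A^+$, whose fibre has weights $<0$.

**Part (a).** Since $m$ is right exact, $m(\pi)$ is the quotient of its value on the projective cover of $\pi$ by the images of the radical morphisms. By Proposition 5.3, this is the space of morphisms from $\mathcal K$ to shifts of $IC_\lambda$, modulo those that factor through morphisms of positive degree between intersection complexes.

The groups $\mathrm{Hom}^i(\mathcal K,\mathcal E_P)$ are pure, by the filtration by cells. So all these morphisms factor through $\mathcal K^+$. Conversely, the projection onto a summand of $\mathcal K^+$ is non-zero on the perverse cohomology of $\mathcal K$, so it is not radical. Hence $\dim m(\pi)$ is the multiplicity of $IC_\lambda$ in $\mathcal K^+$.

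The variety $\exp(\mathfrak s)\hat P_\lambda$ is a contracting transversal slice to the orbit of $\lambda$. So $\dim m(\pi)$ is the multiplicity of the skyscraper $\delta$ at $0$ in $(\mathcal K|_{\mathfrak s})^+$. This is at most $1$, because the stalk of $\mathcal K$ is one-dimensional. With Corollary 4.2, this proves (a).

If $\mathfrak s=0$ or $E=0$, then $\mathcal K|_{\mathfrak s}$ is constant and the theorem is clear. Otherwise, let
$$\mathcal Q=\{(y,[v])\in\mathfrak s\times\mathbb P(E):q_y(v,v)=0\},$$
and let $\mathcal A$ be the direct image of $\mathbb C_{\mathcal Q}$ on $\mathfrak s$. Up to a shift and constant summands, $\mathcal A=\mathcal K|_{\mathfrak s}$. There is a unique morphism $\kappa:\mathcal A\to\delta[2-2d]$ sending $h^{d-1}$ to $1$. We have shown that *$\pi$ is distinguished if and only if $\kappa$ is non-zero on perverse cohomology.*

**Part (b).** Let $\tilde{\mathcal Q}\to\mathcal Q$ be a resolution, equivariant for the contracting action, and let $\tilde{\mathcal Q}^\circ$ be its part over $\mathfrak s\setminus\{0\}$. Let $\tilde{\mathcal A}$ be the direct image of $\mathbb C_{\tilde{\mathcal Q}}$. The fibre of $\mathcal A\to\tilde{\mathcal A}$ has weights $<0$. So the maps from $\mathcal A$ to $\tilde{\mathcal A}$ and to $\mathcal A^+$ factor through each other.

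Write $\mathcal A^+$ as the sum of its skyscraper part and a complement $\mathcal E$. Let $a$ be the image of $h^{d-1}$ in $H^*(\mathfrak s,\mathcal E)=\mathcal E_0$. By the support conditions, this group injects into $H^*(\mathfrak s\setminus\{0\},\mathcal E)$. So $a\neq0$ exactly when $h^{d-1}\ne0$ on $\tilde{\mathcal Q}^\circ$.

If $a\ne0$, then $\kappa$ factors through $\mathcal E$, and $\pi$ is not distinguished. If $a=0$, the skyscraper part is non-zero, because $h^{d-1}\ne0$ on $\tilde{\mathcal Q}$. Then $\pi$ is distinguished.

If $h^{d-1}\ne0$ on $\tilde{\mathcal Q}^\circ$, the tautological line on $\tilde{\mathcal Q}^\circ$ is an obstruction. Conversely, take an obstruction. The class $h^{d-1}$ on $\mathbb P(I)$ pushes forward to the top Chern class of $E/I$, so it is non-zero. It remains non-zero on a resolution of $\mathbb P(I)\times_{\mathcal Q}\tilde{\mathcal Q}$, which is proper and surjective over the smooth variety $\mathbb P(I)$. So it is non-zero on $\tilde{\mathcal Q}^\circ$.

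**Part (c).** Let $v$ be rigid, and put $f(y)=q_y(v,v)$. We work on a small ball around $0$. The vanishing cycle functor $\Phi=R\Gamma_{\{\mathrm{Re}f\ge0\}}(-)|_{f=0}$ is $t$-exact and fixes $\delta$. So it suffices to find a section of $\Phi(\kappa)$.

The class of the point $[v]\in\mathbb P(E)$ pulls back to a class on $\mathcal Q$ supported over $f^{-1}(0)$. This gives $\tau\in H^{2d-2}(f^{-1}(0),\Phi\mathcal A)$, and $\Phi(\kappa)$ sends $\tau$ to $1$. If $\tau$ vanishes on $f^{-1}(0)\setminus\{0\}$, it lifts to a class supported at $0$, which is the required section.

Near $f^{-1}(0)\setminus\{0\}$, the form $q_y(v,\cdot)$ is non-zero on a fixed complement of $\mathbb Cv$. So we can choose $z(y,s)$ in that complement, continuous in $y$ and in $s\in[0,1]$, such that $z(y,0)=0$ and
$$q_y(v+z,v+z)=f(y)-s\,\varepsilon(y),$$
where $\varepsilon$ is a small positive function. The graphs of the maps $y\mapsto[v+z(y,s)]$ meet $\mathcal Q$ only over $\{\mathrm{Re}f\ge0\}$. Their classes with support over that set therefore agree. For $s=1$ the support avoids $f^{-1}(0)$, so $\tau$ vanishes there. ∎

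## 7. Proof of Theorem 3.3: the obstructions

We return to the orthogonal groups. The exponents $(\lambda,\mu)$ give a bigrading of $L=V\oplus V'$. An element $v\in E$ is an operator on $L$ that exchanges $V$ and $V'$ and strictly raises both degrees. An element of $\mathfrak s$ preserves $V$ and $V'$ and strictly lowers both degrees. On each factor of $\hat{\mathfrak g}$, the function $\langle yv,v\rangle$ is a non-zero multiple of $\mathrm{tr}(yv^2)$.

Let $\pi=\pi(\psi,J)$ be distinguished. Write $V_1$ for either of $V,V'$, and $V_2$ for the other.

### 7.1. Linear obstructions

**Lemma 7.1.** *Let $\mathfrak s'\subset\mathfrak s$ be a space of operators on $V_1$ that have square zero and $\lambda$-degree $-1$. Then the map $E\to\mathfrak s'^*$, $v\mapsto v^2$, is dominant.*

*Proof.* On $\mathfrak s'$, the form $q_y$ equals its linear term. Suppose that the map is not dominant. If it is zero, take $I=E$ to get an obstruction.

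Otherwise, resolve the induced rational map $\mathbb P(E)\dashrightarrow\mathbb P(\mathfrak s'^*)$ to a morphism $\varphi$ on a smooth projective variety $\tilde{\mathbb P}$. Choose $[f]$ outside its image. The pairs $(p,y)$ with $y\in\ker\varphi(p)$ and $f(y)=1$ form an affine bundle over $\tilde{\mathbb P}$. On this bundle the tautological line is isotropic and $h^{d-1}\ne0$. This is an obstruction. ∎

Let $(\chi,k)\ne(1,1)$. Take for $\mathfrak s'$ the maps from the $\chi|\cdot|^{(k+1)/2}$-space of $V_1$ to its $\chi|\cdot|^{(k-1)/2}$-space, completed by their adjoints. The relevant component of $v^2$ factors through the $\chi|\cdot|^{k/2}$-space of $V_2$. Comparing ranks gives
$$\min\big(n_{k+1}(\chi),n_{k-1}(\chi)\big)\le n'_k(\chi),\qquad\min\big(n'_{k+1}(\chi),n'_{k-1}(\chi)\big)\le n_k(\chi).\tag{7.1}$$
For $(\chi,k)=(1,0)$ the maps are symmetric or alternating. They still attain full rank, because $n_1(1)$ is even. By §3.2, this proves (3.1), except at $(\chi,k)=(1,1)$ and at ascents $k\ge2$.

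Let $k\ge2$ be an ascent. By (7.1) and (3.2),
$$x_{k-1}=x_k=x_{k+1}-1,\qquad t_{k-2}>t_k.$$
Put $a=(k+1)/2$. Take for $\mathfrak s'$ all the elements of $\mathfrak s$ given by maps
$$V_{1,(a,a)}\oplus V_{1,(a,a-1)}\longrightarrow V_{1,(a-1,a-1)}\oplus V_{1,(a-1,a-2)}.$$
These four spaces have dimensions $x_k+1,\ t_k,\ x_k,\ t_{k-2}$. Only the block from the second to the third is excluded. So a general element of $\mathfrak s'^*$ has rank $x_k+1+t_k$.

On the other hand, $v^2$ factors through the spaces of bidegrees $(a-\frac12,a-\frac12)$ and $(a-\frac12,a-\frac32)$ in $V_2$. Its rank is thus at most $x_k+t_{k-1}$. Hence $t_{k-1}>t_k$, as required.

### 7.2. Two obstructions at the centre

There remains the case $(\chi,k)=(1,1)$. Put
$$r=\dim V_{1,(1,1)},\qquad s=\dim V_{2,(1/2,1/2)},\qquad r_0=\dim V_{1,(0,0)}\ge r,$$
and suppose that $s<r$.

*First obstruction.* Let $Y$ consist of the non-zero tensors $\alpha\otimes z$, with $\alpha\in V_{1,(-1,-1)}$ and $z\in V_{1,(0,0)}$ isotropic. Such a tensor defines $y\in\mathfrak s$ with $y^2=0$, and $q_y(v,v)$ is proportional to $(v\alpha,vz)$. Let $I$ consist of the $v$ for which $v\alpha$ has no component of bidegree $(-\frac12,-\frac12)$. This subbundle is isotropic.

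The variety $Y$ is a $\mathbb C^\times$-bundle over $\mathbb P^{r-1}\times Q$, where $Q$ is the variety of isotropic lines of $V_{1,(0,0)}$. Its Euler class is $\pm(h_1+h_2)$, where $h_1,h_2$ are the two hyperplane classes. The top Chern class of $E/I$ is $h_1^s$, which is non-zero modulo $h_1+h_2$ if $s\le\dim Q$. So we must have $s>\dim Q$. This forces $V_1=V$ and $r_0=r=s+1$, that is,
$$x_0=x_2=x_1+1.$$

*Second obstruction.* We know that $t_0\ge t_1$, and must exclude $t_0=t_1$. Let $Y_0$ be the variety of pairs of lines $(\mathbb C\alpha,\mathbb Ca)$, where
$$\alpha\in V_{(-1,-1)},\qquad a=a_0+b,\quad a_0\in\mathbb C\alpha,\quad b\in V_{(-1,0)}.$$
It is a $\mathbb P^{t_1}$-bundle over $\mathbb P^{s}$. For $z\in V_{(0,0)}$ and $b'\in V_{(0,-1)}$, put
$$y=a_0\wedge z+a\wedge b'+\tfrac12(z,z)\,a_0\wedge b,$$
where $(a\wedge b)w=(a,w)b-(b,w)a$. This is unchanged under $(a,z,b')\mapsto(ca,c^{-1}z,c^{-1}b')$. So $y$ is a function on a vector bundle over $Y_0$. Let $Y$ be the open set where $y\neq0$.

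Choose antilinear isomorphisms $V_{(-1,-1)}\to V_{(0,0)}$ and $V_{(-1,0)}\to V_{(0,-1)}$, both written with a bar. Then $(z,b')=(\bar a_0,\bar b)/\|a\|^2$ is a continuous section of $Y\to Y_0$. So $H^*(Y_0)$ injects into $H^*(Y)$.

Let $I$ consist of the $v$ for which $v\alpha$ has no component of bidegree $(-\frac12,-\frac12)$ and $va$ has no component of bidegree $(-\frac12,\frac12)$. We check that $I$ is isotropic. The form $q_y$ pairs the part of $E$ in $V\otimes V'_c$ with the part in $V\otimes V'_{-c}$. Unless $c=(\pm\frac12,\pm\frac12)$, the operator $y$ kills one of these two parts.

For $c=(-\frac12,-\frac12)$, the operator $y$ kills the part lying in $I$. For $c=(\frac12,-\frac12)$, let $w\in V$ have bidegree $\ge(0,1)$. A direct computation gives
$$\exp(y)\big(w-(a_0,w)(z+b')\big)=w+\big(\tfrac12(z,z)(a_0,w)-(b',w)\big)\,a.$$
So on this part the graph map takes its values in $a\otimes V'_c$, which is orthogonal to $I$.

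If $t_0=t_1$, the top Chern class of $E/I$ is $h_\alpha^s\,h_a^{t_1}$, the class of a point of $Y_0$. This is an obstruction. So $t_0>t_1$, and conditions (i) and (ii) are necessary. ∎

## 8. Proof of Theorem 3.3: construction of a rigid vector

Assume now that $\pi$ satisfies (i) and (ii). At an ascent $k$, the number $x_k$ is odd. For $k\ge2$ this follows from (3.2), and for $k=1$ from the evenness of $x_0$. In particular, no two ascents are consecutive.

### 8.1. A relevant parameter

**Lemma 8.1.** *The representation $\pi$ lies in the packet of a relevant parameter $\tilde\psi$.*

*Proof.* Let $\tilde J$ be the union of the sets $\{k-1,k\}\setminus\{0\}$ over all ascents $k$. Subtract $\sum_{j\in\tilde J}\partial_j$ from the parameter of $\pi$.

Each ascent $k$ lowers $t_i$ by one for $i<k$. An ascent $k\ge2$ raises $x_i$ by $[i\le k]+[i\le k-2]$. An ascent $k=1$ raises only $x_1$, by one. By (ii), the new sequences $\tilde t$ and $\tilde x$ are non-increasing. So the new parameter satisfies (3.1), and it is $\phi_{\tilde\psi}$ for a relevant $\tilde\psi$.

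At an ascent $k$, the number $\tilde x_{k-1}=\tilde x_k$ is even and positive, and $\tilde x_{k-2}>\tilde x_{k-1}$ if $k\ge2$. So the elements of $\tilde J$ are admissible for $\tilde\psi$, and $\pi=\pi(\tilde\psi,\tilde J)$. ∎

Twist the summands $\chi^{\pm1}R_a$ of $\tilde\psi$ with $\chi\ne1$ by $|\cdot|^{\pm is}$, in the same way on $V$ and $V'$. By Proposition 3.2, this gives a family of irreducible induced representations $\pi_s$, with $s$ real and $\pi_0=\pi$.

It suffices to show that $\pi_s$ is distinguished for general $s$. Indeed, write the $\pi_s$ as quotients of the fibres of one bimodule $F\otimes U$. By Lemma 4.1, the invariant forms on these fibres make up a vector bundle. So normalized invariant forms on the $\pi_s$ have a non-zero limit along a sequence $s\to0$. On each $K$-type, the kernel of the quotient map varies continuously. The limit therefore factors through $\pi$.

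### 8.2. Strings and bridges

The *height* of a vector of bidegree $(a,b)$ is $\mathrm{Re}(a+b)$.

A *string* of top $k$ has a basis $u_i$, $|i|\le k$. The vector $u_i$ has character $\chi|\cdot|^{i/2}$, and the $u_i$ lie alternately in $V$ and $V'$. The operator $v$ sends $u_i$ to $\pm u_{i+1}$. The strings with $\chi=1$ and $u_0\in V$ are self-dual, and we take the others in dual pairs.

A *bridge* of type $(k_1,k_2)$, where $0\le k_1\le k_2-2$, has the following basis:

- vectors $u_i$ of character $|\cdot|^{i/2}$, for $k_1+2\le|i|\le k_2$, lying in $V$ for even $i$;
- vectors $p_i^\pm$ of character $\omega^{\pm1}|\cdot|^{i/2}$, for $|i|\le k_1$, lying in $V$ for odd $i$;
- if $k_1=0$, one more vector $u_0\in V$ of trivial character.

Its top is $k_2$. The operator $v$ kills $u_0$ and has non-zero coefficients along the two paths
$$u_{-k_2}\to\cdots\to u_{-k_1-2}\to p^\pm_{-k_1}\to\cdots\to p^\pm_{k_1}\to u_{k_1+2}\to\cdots\to u_{k_2}.$$

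To each ascent $k$ attach a bridge with $k_1=k-1$, where $k_2$ is the first index after $k$ such that $x_{k_2}>x_{k_2+1}$. The sequence $x$ is even and constant on $[k+1,k_2]$, so the intervals $[k_1,k_2]$ are disjoint.

After the bridges are removed, (3.1) holds and $x$ is constant on each $[k_1,k_2]$. So the space $L$ of $\pi_s$ is an orthogonal sum of bridges, self-dual strings and dual pairs of strings. No self-dual string has its top in an interval $[k_1,k_2-1]$. For general $s$, the space $\mathfrak s$ has no component between a bridge and a string that is not self-dual, because the degrees differ by non-integers.

By (2.1), $y$ lies in the kernel of the differential of $y\mapsto q_y(v,\cdot)$ exactly when
$$\mathrm{pr}_{<b}\,(yvb-vyb)=0\quad\text{for every basis vector }b.\tag{8.1}$$
Here $\mathrm{pr}_{<b}$ keeps the components whose two degrees are both smaller than those of $b$.

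**Lemma 8.2.** *Let $L_1$ and $L_2$ be strings or bridges, and let $k$ be the top of $L_1$. Suppose that $L_2$ is a string of top $\ge k$, or a bridge with $k_1>k$. Then (8.1) forces the block $L_1\to L_2$ of $y$ to vanish.*

*Proof.* We use descending induction on the height of $b\in L_1$. It suffices to show that $\mathrm{pr}_{<b}\circ v$ is injective on the span of the basis vectors of $L_2$ of bidegree $\le\deg b-(1,1)$. The operator $v$ sends these to distinct basis vectors that are still below $b$, with one exception.

The exception is $u_{-k_1-2}$ in a bridge, which goes to a combination of $p^+_{-k_1}$ and $p^-_{-k_1}$. Its height is at least $3$ below that of $b$. So at least one of these two vectors is still below $b$. ∎

The lemma applies, in one order or the other, to any two distinct pieces joined by a component of $\mathfrak s$. It also applies to a string paired with itself, so strings and dual pairs of strings are rigid. A bridge needs a non-linear argument.

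**Lemma 8.3.** *On a bridge there are rigid vectors $v_0$ arbitrarily close to $v$.*

*Proof.* Put $\ell=k_2-k_1-1$, $u=u_{-k_2}$ and $w=p^+_{-k_1}$. For any $v'\in\mathbf M$, the operator $v'^2$ is skew. So $(v'^iu,u)=0$ unless $i\equiv2k_2\pmod 4$.

If $\ell=1$, take $v_0=v$. If $\ell\ge2$, add to $v$ a small arrow from the predecessor of $p^+_{k_1}$ to $u_{k_1+3}$, together with its adjoint. This creates two paths of length $2k_2-4$ from $u$ to $u_{k_2}$. They are adjoint to each other and contribute equally. Hence
$$(v_0^{2k_2-4}u,u)\ne0\quad(\ell\ge2),\qquad (v_0^{k_1+k_2-1}w,u)\ne0.\tag{8.2}$$

Suppose that $y$ is small and $q_y(v_0,\cdot)=0$. By (2.1), there is $v_1\in\mathbf M_\mu\cap\exp(y)\mathbf M_\lambda$ close to $v_0$. It raises two distinct self-dual filtrations: the filtration $\mathcal F$ by $2\mu$, and the image $\mathcal F'$ under $\exp(y)$ of the filtration by $2\lambda$. The graded pieces of both have dimension $2$ in degrees $|i|<k_1$ and dimension $1$ in degrees $k_1\le|i|\le k_2$.

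*Step 1: $v_1^{2k_2}=0$.* For $k_1\ge1$, the operator $v_1$ has at most two Jordan blocks, as $v$ does. So if $v_1^{2k_2}\ne0$, its Jordan type is $(2k_2+1,2k_1-1)$, or a single block when $k_1=0$. Both filtrations would then be its weight filtration, which is impossible since they are distinct.

Put $X=\mathcal F^{k_1+2}$ and $X'=\mathcal F'^{k_1+2}$. For either filtration, $v_1$ is non-zero on the graded pieces of degrees $k_1+1,\dots,k_2-1$. So $v_1^{2k_1+2}=0$ on $X^\perp/X$ and on $X'^\perp/X'$. If $k_1=0$, these spaces have dimension $3$, and it follows that $v_1=0$ on them.

*Step 2: $X'=X$.* The $\mathbb C[v_1]$-module $L/X'^\perp$ is cyclic of length $\ell$, generated by $u$. So $b=w+a(v_1)u$ lies in $X'^\perp$ for a unique small polynomial $a$ of degree $<\ell$. The exponents of $a$ are congruent to $\ell$ modulo $2$.

Suppose that $a\neq0$, with lowest term $a_jv_1^j$, so that $j\le\ell-2$. Put $r=2k_2-4-2j\ge2k_1+2$. Then $(v_1^rb,b)=(v_1^rw,w)=0$. We also have $v_1^{k_1+k_2+1}w=0$, and $(v_1^iu,u)=0$ for $i>2k_2-4$. Expanding $(v_1^rb,b)$ gives
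$$\pm a_j^2\,(v_1^{2k_2-4}u,u)+c\,a_j\,(v_1^{k_1+k_2-1}w,u)=0,\qquad c\in\{0,\pm2\}.$$
Since $a_j$ is small and non-zero, this contradicts (8.2). So $w\in X'^\perp$.

If $k_1=0$, apply the same argument to $b=u_0+a(v_1)u$, using $v_1^{\ell+1}u_0=0$. Now $j\equiv\ell-1$ modulo $2$, and the argument excludes $j\le\ell-3$. For $j=\ell-1$, we have $0=(v_1b,w)=a_j(v_1^\ell u,w)$, which again contradicts (8.2). So $u_0\in X'^\perp$.

The module $X^\perp$ is generated by $v_1^\ell u$ and $w$, together with $u_0$ if $k_1=0$. Hence $X'=X$.

*Step 3: $y=0$.* The module $X$ is cyclic, so the two filtrations agree on it. Hence $y$ kills $X$, and it is supported on the span of the $p_i^\pm$ and $u_0$. For $k_1=0$ there is no such non-zero element of $\mathfrak s$. For $k_1\ge1$, the space $X^\perp/X$ is a dual pair of strings, which is rigid. So $y=0$. ∎

### 8.3. End of the proof

Let $v_0\in E$ be the sum of the operators on the strings and of rigid operators on the bridges. Choose the latter close enough to $v$ that the conclusion of Lemma 8.2 persists. Let $\Sigma$ be the germ at $0$ of the scheme $\{y:q_y(v_0,\cdot)=0\}$.

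The group of sign changes on the orthogonal summands fixes $v_0$, so it acts on $\Sigma$. By Lemma 8.2 it acts trivially on the tangent space of $\Sigma$, hence trivially on $\Sigma$. So $\Sigma$ consists of block diagonal elements. Every block is rigid, so $\Sigma$ is supported at $0$.

Thus $v_0$ is rigid. By Theorem 2.3(c), $\pi_s$ is distinguished for general $s$, and therefore so is $\pi$. ∎

## 9. Some complements

### 9.1. The conjecture for Arthur packets

Theorem 3.3 and Lemma 8.1 prove the conjecture of [GGP, §7] for $G$.

**Corollary 9.1.** *Every distinguished member of an Arthur packet of $G$ lies in the packet of a relevant parameter.*

### 9.2. The $L$-packets of Arthur type

**Corollary 9.2.** *The representation with Langlands parameter $\phi_\psi$ is distinguished if and only if one of the following holds.*

*(a) The parameter $\psi$ is relevant.*

*(b) The component $\psi_V$ does not contain the trivial representation, $\psi_{V'}$ contains $\omega R_1\oplus\omega^{-1}R_1$, and replacing this summand by $R_2$ makes $\psi$ relevant.*

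*The two cases are mutually exclusive.*

*Proof.* Here $J=\emptyset$, so $x_{k+1}\le x_{k-1}$. By (ii), the only possible ascent is $k=1$. Having no ascent is case (a). Given (i), having this ascent means $x_0=x_2=x_1+1$ and $t_0>t_1$, which is case (b). ∎

**Example 9.3.** For $\mathrm{SO}_6\times\mathrm{SO}_5$, take $\psi_V=R_3\oplus R_3$ and $\psi_{V'}=R_2\oplus\omega R_1\oplus\omega^{-1}R_1$. This is case (b), so the conjecture of [GGP, §6] fails over $\mathbb C$.

The example can be checked directly. The representation of $\mathrm{SO}_6$ is the space of half-densities on $\mathbb P^3$. The group $\mathrm{SO}_5$ acts transitively on $\mathbb P^3$, so the restriction is induced from the trivial character of $\mathrm{GL}_2$. By [MR, §8], it is the sum of the two members of $\Pi(R_2\oplus R_2)$. The non-spherical member has Langlands parameter $\phi_{\psi_{V'}}$.

### 9.3. Unipotent packets

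**Corollary 9.4.** *Let $\psi$ be trivial on $\mathbb C^\times$. If $\psi$ is not relevant, no member of $\Pi(\psi)$ is distinguished. If $\psi$ is relevant, the distinguished members are the $\pi(\psi,J)$ with*
$$J=\bigcup_{k\in K}\{k-1,k\}\setminus\{0\}.$$
*Here $K$ runs over the sets of positive integers, no two of them consecutive, whose elements $k$ satisfy:*

- *$D_{k-1}$ and $D_k$ are even and positive;*
- *$D_{k-2}>D_{k-1}$ if $k\ge2$;*
- *$D_{k-1}=D_k$ or $D_k>D_{k+1}$.*

*Proof.* Put $\epsilon_k=t_{k-1}-t_k$. Then $\epsilon_k+\epsilon_{k+1}=[k\in J]$. So $t$ is non-increasing exactly when $J$ has the displayed form, with $\epsilon$ the indicator function of a set $K$ having no consecutive elements. In that case,
$$x_0-x_1=D_0-D_1+\epsilon_1-\epsilon_2,\qquad x_k-x_{k+1}=D_k-D_{k+1}-\epsilon_k-\epsilon_{k+2}\quad(k\ge1).$$
Condition (ii) gives $D_k-D_{k+1}\ge\epsilon_{k+2}$ for all $k\ge0$. When $k=0$ and $\epsilon_1=1$, this uses that $D_0$ and $D_1$ are even. Together with (i), this gives relevance and the second condition in the list. The first condition comes from admissibility.

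Given these conditions, the ascents are the $k\in K$ with $D_k=D_{k+1}$. For such $k$, (ii) says that $D_{k-1}=D_k$, which is the third condition. Conversely, relevance and the three conditions make $J$ admissible and give (i) and (ii). ∎

For example, take $D_k=2(n-k)$ for $0\le k\le n$, with no other summands. The packet has $2^{n-1}$ members. The number of distinguished ones is the Fibonacci number $F_{n+1}$, where $F_1=F_2=1$.
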